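\documentclass{amsart}
\usepackage{mathtools, amssymb, mathrsfs, enumerate, hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\QQ{\mathbb{Q}} \newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}} \newcommand\PP{\mathbb{P}}
\newcommand\cA{\mathscr{A}} \newcommand\cC{\mathscr{C}}
\newcommand\cK{\mathscr{K}} \newcommand\cL{\mathscr{L}}
\newcommand\cP{\mathscr{P}} \newcommand\cQ{\mathscr{Q}}
\newcommand\cT{\mathscr{T}} \newcommand\cZ{\mathscr{Z}}
\newcommand\fa{\mathfrak{a}} \newcommand\fd{\mathfrak{d}}
\newcommand\fn{\mathfrak{n}} \newcommand\fw{\mathfrak{w}}
\newcommand\Nm{\mathrm{N}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
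\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[The section conjecture for twists of hyperelliptic curves]{On Grothendieck's section conjecture for twists of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every quadratic twist of any hyperelliptic or bielliptic curve over any number field satisfies Grothendieck's section conjecture. The main step is to show that the Galois section of a fixed point of the involution is isolated among all sections. As a further consequence, over every number field the conjecture holds for Fermat curves and modular curves of sufficiently divisible level. We use the recent proof of the $p$-adic section conjecture, and we make no hypothesis on Mordell--Weil or Tate--Shafarevich groups.
\end{abstract}

\maketitle

Throughout, a curve is a smooth, projective, geometrically connected variety of dimension $1$. It is hyperbolic if its genus is at least $2$.

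Let $C$ be a hyperbolic curve over a number field $k$ with absolute Galois group $G_k$. A \emph{Galois section} of $C$ is a continuous splitting of $\pi_1(C)\to G_k$, taken up to conjugation by $\pi_1(C_{\bar k})$, and $\Pi_{C/k}(k)$ is the set of Galois sections. A rational point $P$ defines a section $s_P$. Grothendieck's \emph{section conjecture} \cite{gro97} predicts that
\[C(k)\to\Pi_{C/k}(k),\qquad P\mapsto s_P\]
is a bijection, and that the same holds over every field finitely generated over $\QQ$. The map is injective by the Mordell--Weil theorem. The main results on surjectivity are the following.

\begin{itemize}
\item The first examples were curves with no sections at all \cite{sti10} \cite{harari-szamuely} \cite{hain}. G.~Bresciani \cite{bresciani} found the first ones of index $1$. They are twisted forms of curves with many automorphisms, defined over transcendental extensions of the base field.
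\item In 2026, a preprint of OpenAI \cite{openai} proved the analogous conjecture over $p$-adic fields. Together with results of M.~Stoll \cite{stoll}, this gives the conjecture for curves over number fields with a non-constant map to an abelian variety of rank $0$ whose Tate--Shafarevich group has trivial divisible part. This includes $X_0(n)$ and $X_1(n)$ over $\QQ$.
\item Z.-P.~Zhou \cite{zhou} proved it for the Fermat curves over $\QQ$, using modularity to reduce to the previous case.
\item M.~Luo and T.~Watanabe \cite{luo-watanabe} proved it for the generic pointed curve of genus at least $3$.
\end{itemize}

As far as we know, every proof of the conjecture for a curve over a number field which has a rational point goes through an abelian variety of rank $0$. When the rank is positive, the abelianized sections form an uncountable set, and it is not known whether $\Pi_{C/k}(k)$ is finite. The best general result is due to L.~A.~Betts and J.~Stix \cite{betts-stix}: if $k$ contains no CM field, the Galois sections determine only finitely many points of $C(k_v)$ for each finite place $v$.

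\subsection*{Twisted forms}

Let $\iota$ be an involution of $C$. A quadratic character $\chi$ of $G_k$ defines a twisted form $C^\chi$, and the fixed locus of $\iota$ is the same on all twists. Order the characters by the norm of their conductor. A property holds for \emph{almost all} $\chi$ if the exceptions have density $0$.

\begin{theorem}\label{theorem:twists}
Let $C$ be a hyperbolic curve over a number field $k$, with an involution $\iota$ such that $C/\iota$ has genus $0$ or $1$. For almost all $\chi$, every Galois section of $C^\chi$ comes from a rational point fixed by $\iota$. In particular, $C^\chi$ satisfies the section conjecture for almost all $\chi$.
\end{theorem}

The theorem applies to every hyperelliptic curve, hence to every curve of genus $2$.

\begin{example}
Take $k=\QQ$. For almost all squarefree $d$, the curve $dy^2=x^5-x-1$ has exactly one Galois section, the one of its point at infinity. The curves
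\[dy^2=(x^2+x+1)(x^3-19)(x^3-2)\]
all have index $1$ and points over every completion of $\QQ$, and almost all of them have no Galois section.
\end{example}

The statement that almost all twists of a hyperelliptic curve have no \emph{rational points} other than Weierstrass points is a weak form of a conjecture of A.~Granville \cite{granville}, and it is proved in \cite{newpoints}. The passage from points to sections is the content of the section conjecture. The difficulty is that Faltings's finiteness theorem is not available for sections, and our second theorem serves as a substitute.

\subsection*{\'Etale neighbourhoods}

The set $\Pi_{C/k}(k)$ has a natural topology, recalled in \S\ref{sect:selmer}. The section conjecture predicts that it is discrete.

\begin{theorem}\label{theorem:isolated}
Let $C$, $\iota$ and $k$ be as in Theorem~\ref{theorem:twists}, and let $P\in C(k)$ be fixed by $\iota$. Then $s_P$ is an isolated point of $\Pi_{C/k}(k)$. Furthermore, there is a finite \'etale cover $C'\to C$ over $k$ such that $C'$ has a rational point above $P$ and satisfies the section conjecture.
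\end{theorem}

For these curves, this is a version of \cite[Theorem 2]{bresciani} in which the cover has a rational point and the base field is not extended. It also gives an asymptotic form of the results of \cite{openai} and \cite{zhou} on modular and Fermat curves over an arbitrary number field.

\begin{theorem}\label{theorem:towers}
For every number field $k$ there is an integer $n_0\ge1$ such that, for every positive multiple $n$ of $n_0$, the Fermat curve $x^n+y^n=z^n$ and the modular curves $X_0(n)$ and $X_1(n)$ satisfy the section conjecture over $k$.
\end{theorem}

We do not prove the conjecture for every twist, and we give no effective bound on the exceptions in Theorem~\ref{theorem:twists}. We also do not know whether Theorem~\ref{theorem:isolated} holds for an arbitrary rational point.

\subsection*{Method}

To prove Theorem~\ref{theorem:isolated}, we construct a family of abelian surfaces over an \'etale cover of $C$ whose fibre above $P$ is isogenous to a product of two non-isogenous elliptic curves without complex multiplication. By a lemma of Faltings, a section close to $s_P$ gives Galois representations with the same semisimplifications as those of this product. The Weil pairing then forces the representations to split. We turn the splitting into an endomorphism of bounded degree of the fibre at which the section reduces, for a set of primes of density $1$. Only finitely many fibres have such an endomorphism, and this identifies the section.

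To prove Theorem~\ref{theorem:twists}, we show that for almost all $\chi$ a section of $C^\chi$ gives a section of one of finitely many curves which do not depend on $\chi$. The primes at which $\chi$ ramifies force this section to be close to an isolated one.

Faltings's lemma was applied to Galois sections in \cite{betts-stix}, following \cite{lawrence-venkatesh}. Our \'etale covers come from a construction of F.~Bogomolov and Yu.~Tschinkel \cite{bogomolov-tschinkel}. The character sums of \S\ref{sect:symbols} are handled by the method of \cite{heath-brown} and \cite{fouvry-kluners}; see \cite{fimr} \cite{smith} for its use over number fields.

\subsection*{The local conjecture}

A Galois section of a curve over a number field is \emph{Selmer} if its restriction to every completion comes from a point. We prove the three theorems for Selmer sections. They then hold as stated, because every Galois section of a hyperbolic curve over a finite extension of $\QQ_p$ \cite[Theorem 1.1]{openai} or over $\mathbb{R}$ \cite[Corollary 3.13]{mochizuki} comes from a rational point. This is our only use of \cite{openai}.

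\section{Selmer sections}\label{sect:selmer}

Let $Z$ be a curve of positive genus over a number field $L$, with Jacobian $J$, and let $\Sel(Z/L)$ be its set of Selmer sections. Two sections $s,t$ have a difference $\kappa(s,t)\in H^1(L,\prod_\ell T_\ell J)$, the class of the abelianized cocycle $\gamma\mapsto s(\gamma)t(\gamma)^{-1}$. For the sections of two points, this is the Kummer class of their difference in $J$.

The Kummer map is injective on $J(L_w)$ for every prime $w$ of $L$. Hence a Selmer section $s$ determines a unique point $x_w(s)\in Z(L_w)$. Reduction modulo $w$ refers to a fixed smooth proper model, which exists away from finitely many primes.

A \emph{neighbourhood} of $s$ is a finite \'etale cover $Z'\to Z$ to which $s$ lifts. The sets of sections which lift to a given neighbourhood are open and closed, and they form a basis of a Hausdorff topology \cite[Chapter 4]{sti13}. Equivalently, two sections are close if they are conjugate modulo a small characteristic open subgroup of $\pi_1(Z_{\bar L})$.

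Modulo any such subgroup there are only finitely many Selmer sections, by the theorems of Chevalley--Weil and Hermite. The Selmer condition is closed, because the local points form compact sets. Therefore $\Sel(Z/L)$ is compact. Images of Selmer sections, their restrictions to finite extensions and their lifts to neighbourhoods are again Selmer, with compatible local points.

Part (i) of the next lemma is due to Stoll and Stix, see \cite[Theorems 3.11 and 8.2]{stoll} and \cite{sti15}. We include a proof because we need the uniform version (ii).

\begin{lemma}\label{lemma:stoll}
\begin{enumerate}[(i)]
\item Let $D\subset Z$ be a finite subscheme and $s\in\Sel(Z/L)$. If $x_w(s)$ reduces into $D$ for a set of primes $w$ of density $1$, then $s=s_P$ for some $P\in D(L)$.
\item Let $F\subset Z(L)$ be finite, and let $\cK\subset\Sel(Z/L)$ be a compact set containing no $s_P$ with $P\in F$. There are finitely many sets of primes $\cC_1,\dots,\cC_m$ of positive density with the following property. For each $s\in\cK$ there is an $i$ such that $x_w(s)$ reduces into $F$ for no $w\in\cC_i$.
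\end{enumerate}
\end{lemma}

\begin{proof}
Let $F\subset Z(L)$ be finite, and suppose that $\kappa(s,s_P)\neq0$ for all $P\in F$. We claim that there are an integer $N$ and a set of primes $w$ of positive density at which all the classes $\kappa(s,s_P)$ are non-zero in $H^1(L_w,J[N])$. If $w\nmid N$ is such a prime, then $x_w(s)$ does not reduce into $F$, because the kernel of reduction in $J(L_w)$ is divisible by $N$.

For each $P$, choose a prime $\ell_P$ at which $\kappa(s,s_P)$ is non-zero, and a cocycle $c_P:G_L\to T_{\ell_P}J$ representing that component. It suffices to find $\gamma\in G_L$ with
\begin{equation}\label{eq:cocycle}
c_P(\gamma)\notin(\gamma-1)T_{\ell_P}J\qquad\text{for all }P\in F.
\end{equation}
Indeed, \eqref{eq:cocycle} is detected modulo some $N$, so it is an open condition on $\gamma$ and Chebotarev's theorem applies.

Let $H\subset G_L$ be the kernel of the action on $\prod_PT_{\ell_P}J$. By \cite{bogomolov}, the image of $G_L$ in $\mathrm{GL}(T_\ell J)$ contains an open subgroup of the homotheties. Take an element of $G_L/H$ acting on $T_{\ell_P}J$ as a homothety of infinite order. A power of its pro-$\ell_P$ part is central in $G_L/H$, and therefore $H^1(G_L/H,V_{\ell_P}J)=0$. Thus each $c_P$ whose class is not torsion restricts to a non-zero homomorphism on $H$, whose kernel has measure zero. Choose $\gamma_0\in H$ outside all these kernels. Then \eqref{eq:cocycle} holds near $\gamma_0$ for these $P$.

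If the class of $c_P$ is torsion, then $c_P(\gamma)=(\gamma-1)v$ with $v\in V_{\ell_P}J\smallsetminus T_{\ell_P}J$, and the condition for $P$ holds whenever $\gamma-1$ is injective. So any Frobenius element close to $\gamma_0$ satisfies \eqref{eq:cocycle}. This proves the claim.

To prove (i), apply the claim over a Galois extension $L'$ which splits $D$. We get $\kappa(s,s_P)=0$ over $L'$ for some $P\in D(L')$, hence $x_{w'}(s)=P$ for all primes $w'$ of $L'$. Comparing the primes above a split prime of $L$ shows that $P\in D(L)$. The same argument applies to a lift of $s$ to any neighbourhood, and gives a rational point above $P$. Hence $s_P$ lifts to every neighbourhood of $s$, that is, $s=s_P$.

In (ii), each $s\in\cK$ satisfies the hypothesis of the claim, by (i). The set of primes obtained for $s$ also works for all sections close to $s$, since the classes modulo $N$ are locally constant. We conclude by compactness.
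\end{proof}

\section{A criterion for isolated sections}\label{sect:criterion}

Let $Z$ be a curve of positive genus over $\bar\QQ$. We call a point $P\in Z(\bar\QQ)$ \emph{rigid} if $s_P$ is isolated in $\Sel(Z/L)$ for every model of $(Z,P)$ over a number field $L$. It is enough to check this for one model and all sufficiently large $L$. Indeed, restriction to a finite extension is continuous, and only $s_P$ restricts to $s_P$ by Lemma~\ref{lemma:stoll}(i).

\begin{lemma}\label{lemma:transfer}
Let $f:Z\to Z'$ be a non-constant map of curves of positive genus over $\bar\QQ$. If $f(P)$ is rigid, then $P$ is rigid. The converse holds if $f$ is \'etale.
\end{lemma}

\begin{proof}
The set of Selmer sections mapping to $s_{f(P)}$ is finite by Lemma~\ref{lemma:stoll}(i), and it is open if $f(P)$ is rigid. If $f$ is \'etale, every neighbourhood of $s_P$ is also a neighbourhood of $s_{f(P)}$, and this gives the converse.
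\end{proof}

\begin{proposition}\label{proposition:criterion}
Let $\cA\to Z$ be a non-isotrivial, principally polarized abelian scheme of relative dimension $2$. Assume that the fibre $\cA_P$ is isogenous to $E_1\times E_2$, where $E_1$ and $E_2$ are non-isogenous elliptic curves over $\bar\QQ$ without complex multiplication. Then $P$ is rigid.
\end{proposition}

\begin{proof}
The geometric generic fibre of $\cA$ is simple. Otherwise, over a finite cover of $Z$ it would be isogenous to a product of elliptic curves with good reduction everywhere. These have constant $j$-invariant, since $Z$ is projective, and $\cA$ would be isotrivial.

Let $L$ be a number field over which all the data, including the isogeny, are defined. Extend $\cA$ to a principally polarized abelian scheme over a smooth proper model $\cZ$ of $Z$, away from a finite set of primes $S$ containing those above $2$.

Composing $s\in\Sel(Z/L)$ with the monodromy of $\cA$, we get for each $\ell$ a representation of $G_L$ on a lattice $T_{s,\ell}$ in a $4$-dimensional $\QQ_\ell$-vector space $V_{s,\ell}$. The Weil pairing is an equivariant symplectic form on $V_{s,\ell}$ with values in $\QQ_\ell(1)$. The restriction of $T_{s,\ell}$ to $G_{L_w}$ is the Tate module of $\cA_{x_w(s)}$. For $w\notin S$, let $B_w$ be the fibre of $\cA$ at the reduction of $x_w(s)$. If $w\nmid\ell$, then $T_{s,\ell}$ is unramified at $w$, and it is identified with $T_\ell B_w$ compatibly with Frobenius.

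{\bf Step 1.} \emph{If $s$ is close to $s_P$, the semisimplification of $V_{s,\ell}$ is $V_\ell E_1\oplus V_\ell E_2$ for every $\ell$.}

By Faltings's lemma \cite[proof of Satz 5]{faltings}, there is a finite set $W$ of primes outside $S$ such that two $4$-dimensional $\QQ_2$-representations of $G_L$, unramified outside $S$ and with the same Frobenius traces at $W$, have the same character. The trace on $V_{s,2}$ at $w\in W$ is an integer of absolute value at most $4\sqrt{\Nm w}$. If $s$ is close to $s_P$, it is congruent to the trace for $s_P$ modulo a high power of $2$, and so the two are equal. Hence $V_{s,2}$ and $V_{s_P,2}$ have the same character. The Frobenius trace of $B_w$ does not depend on $\ell$, so the same holds for every $\ell$ by Chebotarev's theorem. Fix such an $s$ from now on.

{\bf Step 2.} \emph{We have $V_{s,\ell}\simeq V_\ell E_1\oplus V_\ell E_2$. If $e_\ell$ is the projector onto the first summand, there is an integer $M\ge1$, independent of $s$ and $\ell$, such that $Me_\ell$ preserves $T_{s,\ell}$.}

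By \cite[Th\'eor\`eme 6]{serre} and the isogeny theorem of \cite{faltings}, the action on the torsion of $E_1\times E_2$ maps $G_L$ onto an open subgroup of
\begin{equation}\label{eq:serre}
\{(g_1,g_2)\in\mathrm{GL}_2(\hat\ZZ)^2\mid\det g_1=\det g_2\}.
\end{equation}
In particular $V_\ell E_1$ and $V_\ell E_2$ are irreducible and not isomorphic. Let $U\subset V_{s,\ell}$ be an irreducible subrepresentation. It is one of the two, and $V_{s,\ell}/U$ is the other. If $U$ were isotropic we would have $V_{s,\ell}/U\simeq U^\vee(1)\simeq U$, which is false. So $V_{s,\ell}=U\oplus U^\perp$.

For some $m\ge1$ there are $\gamma_1,\gamma_2\in G_L$ with images $\left(\begin{psmallmatrix}1&m\\0&1\end{psmallmatrix},1\right)$ and $\left(\begin{psmallmatrix}1&0\\m&1\end{psmallmatrix},1\right)$ in \eqref{eq:serre}. The element
\[(\gamma_1-1)(\gamma_2-1)+(\gamma_2-1)(\gamma_1-1)\in\ZZ[G_L]\]
preserves $T_{s,\ell}$ and acts as $m^2e_\ell$. Take $M=m^2$.

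{\bf Step 3.} \emph{For a set of primes $w$ of density $1$, there is an $\alpha\in\End(B_w)$ with}
\begin{equation}\label{eq:endo}
\alpha^\dagger=\alpha,\qquad\alpha^2=M\alpha,\qquad\alpha\neq0,M,
\end{equation}
\emph{where $\dagger$ is the Rosati involution.}

Let $a_1,a_2$ be the Frobenius traces of $E_1,E_2$ at $w$. Consider the primes $w\notin S$ whose norm is a prime number $p>16$ and for which $a_1\neq a_2$. They have density $1$, because the image of $G_L$ in \eqref{eq:serre} is open. Let $\phi$ be the Frobenius endomorphism of $B_w$, so that $\phi^\dagger=p/\phi$, and set
\[\alpha=M\,\frac{\phi+\phi^\dagger-a_2}{a_1-a_2}\in\End(B_w)\otimes\QQ.\]
For $\ell\neq p$, the element $\phi+\phi^\dagger$ acts as $a_i$ on the summand $V_\ell E_i$ of $V_\ell B_w$. So $\alpha$ acts as $Me_\ell$, and it preserves $T_\ell B_w$. The denominator is prime to $p$, since $0<|a_1-a_2|\le4\sqrt p<p$. Hence $\alpha$ is an endomorphism, and it satisfies \eqref{eq:endo}.

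{\bf Step 4.} The endomorphisms of fibres of $\cA$ which satisfy \eqref{eq:endo} form a scheme of finite type over $\cZ$, because their graphs have a fixed Hilbert polynomial. Its image in $\cZ$ is constructible. It misses the generic point, since the geometric generic fibre is simple. Therefore, away from finitely many primes, it is contained in the closure of a finite subscheme $D\subset Z$, which does not depend on $s$.

By Step 3 and Lemma~\ref{lemma:stoll}(i), $s$ comes from a point of $D(L)$. So $s_P$ lies in a finite open subset of $\Sel(Z/L)$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:isolated}}\label{sect:isolated}

We work over $\bar\QQ$ until the last paragraph of this section.

\subsection{A complete family of abelian surfaces}

Let $c=\sqrt{-2}$, let $t_\pm$ be the roots of $t^2+6t+1$, and consider the family
\[H_t:\quad y^2=(u^2+1)(u^4-cu^3+ctu-t).\]

\begin{lemma}\label{lemma:family}
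For $t\notin\{0,\infty,t_+,t_-\}$, the curve $H_t$ has genus $2$. At each of these four values, the Jacobian acquires good reduction after a base change whose ramification index is divisible by $12$. The family of Jacobians is not isotrivial, and its fibre at $t=-1$ satisfies the hypothesis of Proposition~\ref{proposition:criterion}.
\end{lemma}

\begin{proof}
The roots of the quartic factor are the solutions of $\psi(u)=t$, where
\[\psi(u)=\frac{u^3(u-c)}{1-cu},\qquad\psi'(u)=\frac{-3c\,u^2(u^2+1)}{(1-cu)^2}.\]
The map $\psi$ has ramification index $3$ at $0$ and $\infty$, which it fixes, and index $2$ at $\pm i$, which it maps to the two points $t_\pm$. It has no other critical points. This proves the first assertion.

Let $t_0\in\{0,t_+,t_-\}$ and put $t=t_0+\tau^{12}$. Three of the six roots have the form $u_0+\tau^{2e}(c_j+O(\tau))$ with $c_1,c_2,c_3$ distinct. Here $u_0=0$ and $e=2$ if $t_0=0$, while $u_0=\pm i$ and $e=3$ otherwise. The other three roots have distinct limits, different from $u_0$. So the reduction of the equation modulo $\tau$ has geometric genus $1$. The substitution $u=u_0+\tau^{2e}u'$, $y=\tau^{3e}y'$ gives a second component of genus $1$, of the form $y'^2=\mathrm{const}\cdot\prod_j(u'-c_j)$. Hence the Jacobian has good reduction over $\bar\QQ[[\tau]]$, with the product of these two elliptic curves as special fibre. The substitution $(u,t)\mapsto(1/u,1/t)$ preserves the family up to a quadratic twist by $-t$, and this settles $t_0=\infty$.

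For $t=-1$, put $v=u+1/u$ and $z=y(u\mp1)/u^2$. We get two quotients of degree $2$,
\[z^2=v(v\mp2)(v^2-cv-2),\]
which are exchanged by $(v,c)\mapsto(-v,-c)$. Call them $E_1$ and $E_2$. In the coordinate $X=2/v-1$, the first one is isomorphic to $Y^2=X(X^2+(2+c)X+c-1)$. Using $5+c=-(1-c)^3$ and $3=(1-c)(1+c)$, we find
\[j(E_1)=\frac{256\,(5+c)^3}{6\,(c-1)^2}=-\frac{128\,(1-c)^6}{1+c},\qquad j(E_2)=-\frac{128\,(1+c)^6}{1-c}.\]
The elements $1\pm c$ generate the two primes of $\ZZ[c]$ above $3$. Neither invariant is integral, so neither curve has complex multiplication. At the prime $(1-c)$ only $E_1$ has potentially good reduction, so they are not isogenous. It follows that the Jacobian of $H_{-1}$ is isogenous to $E_1\times E_2$.

Finally, the special fibre at $t=0$ has a factor with $j=0$, so the family is not isotrivial.
\end{proof}

\subsection{Increasing the ramification}\label{subsect:Y}

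The following construction is adapted from \cite{bogomolov-tschinkel}. Let $E:y^2=x^3+Ax+B$ be an elliptic curve with origin $O$, and let $a_1,\dots,a_4$ be the values of $x$ at the points of order $3$. Define
\[Y_E\to E\]
to be the cover obtained by adjoining $\sqrt{x-a_1},\dots,\sqrt{x-a_4}$. It has ramification index $2$ above the points of order $3$, and it is \'etale elsewhere.

The curve $Y_E$ maps onto the genus $1$ curve $E_0:v^2=\prod_i(x-a_i)$. The $a_i$ are the roots of the quartic $3x^4+6Ax^2+12Bx-A^2$, whose invariant of degree $2$ is $12\cdot3\cdot(-A^2)+(6A)^2=0$. Hence $j(E_0)=0$. The preimage in $Y_E$ of the two points at infinity of $E_0$ is the preimage of $O$. Along it, $Y_E\to E_0$ has ramification index $2$, because $x$ has a double pole at $O$.

Say that a pointed curve $(Z,P)$ has \emph{level} $n$ if there is a non-constant map $f:Z\to E$ to an elliptic curve such that $f(P)=O$ and the divisor $f^*O$ is divisible by $n$. For instance, $Y_E$ has level $2$ at every point above $O$.

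\begin{proposition}\label{proposition:level}
If $(Z,P)$ has level $2$, then $P$ is rigid.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:transfer} we may replace $(Z,P)$ by any pointed \'etale cover. We do so several times, each time taking a component of a normalized fibre product. These covers are \'etale by Abhyankar's lemma.

Suppose that $f:Z\to E$ gives an even level $n$. Pull back along $f$ the composite of $Y_E\to E$ and $[3]:E\to E$, which is branched only at $O$, with indices at most $2$. Choose a point above $P$ whose image in $Y_E$ maps to $O$ under $Y_E\to E$. The resulting map to $E_0$ gives level $2n$. Doing this twice, we may assume that $f$ gives level $8$ and that $j(E)=0$.

Pull back $[3]:E\to E$ along $f$. We get a map to $E$ whose ramification indices above $E[3]$ are all divisible by $8$. Compose it with $E\to E/\mu_3\simeq\PP^1$, which is totally ramified at three points of $E[3]$, one of them being $O$. With a suitable coordinate on $\PP^1$, we obtain a map $g:Z\to\PP^1$ with $g(P)=1$, whose ramification indices above $0$, $1$ and $\infty$ are all divisible by $24$.

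Finally, consider
\[\beta(t)=\frac{(t^2+6t+1)^2}{(t-1)^4},\qquad\beta(t)-1=\frac{16\,t\,(t+1)^2}{(t-1)^4}.\]
By Riemann--Hurwitz, $\beta$ is branched only at $0$, $1$ and $\infty$. Its indices divide $4$; they are $1$ at $t=0,\infty$ and $2$ at $t=t_\pm$. Pulling back $\beta$ along $g$, we obtain a map $t:Z\to\PP^1$ with $t(P)=-1$, whose ramification indices above $0,\infty,t_+,t_-$ are all divisible by $12$. By Lemma~\ref{lemma:family}, the Jacobian of $H_t$ extends to a principally polarized abelian scheme over $Z$, to which Proposition~\ref{proposition:criterion} applies.
\end{proof}

\subsection{Conclusion}

Let $C,\iota,P$ be as in Theorem~\ref{theorem:isolated}. If $C/\iota$ has genus $1$, then $(C,P)$ has level $2$. If it has genus $0$, let $E\to C/\iota$ be the double cover branched at the images of four Weierstrass points other than $P$. The normalization of $C\times_{C/\iota}E$ is \'etale over $C$, and it has level $2$ at the points above $P$. In both cases $P$ is rigid, so $s_P$ is isolated over $k$.

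Choose a neighbourhood $C'\to C$ of $s_P$ to which no other Selmer section lifts. It has a rational point above $P$. Every Selmer section of $C'$ maps to $s_P$, and so comes from a rational point by Lemma~\ref{lemma:stoll}(i). \qed

\section{About the residue symbols of a squarefree ideal}\label{sect:symbols}

In this section we prove Propositions~\ref{proposition:thin} and~\ref{proposition:four}, which say that certain descent classes are trivial for almost all twists. Only their statements are used later, and the reader may prefer to see them at work in \S\ref{sect:twists} before reading the proofs.

Fix a finite Galois extension $L/k$ with group $\Gamma$. Fix also a finite set $S$ of places of $k$ containing the archimedean ones, those above $2$ and those ramified in $L$. The letters $p,q$ now denote primes of $k$ outside $S$, and $\fd$ is a squarefree ideal prime to $S$. A property holds for \emph{almost all} $\fd$ if it has $o(T)$ exceptions of norm at most $T$. Put $\epsilon=1/(16|\Gamma|^2)$.

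\begin{proposition}\label{proposition:thin}
Let $\cQ$ be a set of primes of $k$ of upper density less than $\epsilon$. For almost all $\fd$ the following holds. Suppose that $\delta\in L^*$ has even valuation away from $S$ and $\fd$, and that it is a square in $L_w$ for every $w$ above a prime $p\mid\fd$ with $p\notin\cQ$. Then $\delta$ is a square.
\end{proposition}

For the second statement, let $f\in k[x]$ be separable of even degree $n\ge6$, and put $A=k[x]/(f)=k[\theta]$. Assume that the roots of $f$ lie in $L$ and are $S$-integers, and that their differences are $S$-units and squares in $L$. We identify a root $e$ with the homomorphism $A\to L$ sending $\theta$ to $e$. Call $\delta\in A^*$ \emph{adapted} to $\fd$ if the following two conditions hold.
\begin{itemize}
\item The element $\delta$ has even valuation away from $S$ and $\fd$.
\item For each $p\mid\fd$ there are a root $e\in k_p$ of $f$ and a unit $c_p$ of $k_p$ such that $\delta$ has odd valuation at the prime of $A$ given by $e$, and equals $c_p(e-\theta)$ modulo squares at the other primes above $p$.
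\end{itemize}

\begin{proposition}\label{proposition:four}
For almost all $\fd$ the following holds. If $\delta$ is adapted to $\fd$, there are four distinct roots $e_1,\dots,e_4$ of $f$ such that $e_1(\delta)\cdots e_4(\delta)$ is a square in $L$.
\end{proposition}

In both proofs we may enlarge $S$, replacing $\fd$ by its part prime to the new set.

\subsection{Small primes}

Let $T$ be large, $\cL=\log\log T$ and $R=(\log T)^B$, where $B$ is a large constant to be chosen later. If $\Nm\fd\le T$, write
\[\fd=\fa\,p_1\cdots p_r,\]
where $\fa$ is the product of the prime factors of norm at most $R$. In the setting of Proposition~\ref{proposition:four}, put $\cQ=\emptyset$. Call $\fd$ \emph{typical} if
\begin{itemize}
\item $r\le2\cL$, and the number $\omega(\fa)$ of prime factors of $\fa$ is at most $\sqrt{\cL}$;
\item at least $\cL/(2|\Gamma|)$ of the $p_\nu$ split completely in $L$;
\item at most $2\epsilon\cL$ of the $p_\nu$ lie in $\cQ$.
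\end{itemize}
By Chebotarev's theorem and the Tur\'an--Kubilius inequality, all but $o(T)$ of the ideals $\fd$ are typical. In a fixed \'etale $k$-algebra, the elements with even valuation away from $S$ and $\fa$ fall into $2^{O(1+\omega(\fa))}$ square classes.

\begin{lemma}\label{lemma:small}
For all but $o(T)$ ideals $\fd$ of norm at most $T$, the following holds. If $\delta\in L^*$ has even valuation away from $S$ and $\fa$, and is a square at all primes above those $p_\nu$ which are not in $\cQ$, then $\delta$ is a square.
\end{lemma}

\begin{proof}
Fix $u\ge1$. The mean of $\log\Nm\fa$ is $O(\log R)$, so $\Nm\fa\le R^u$ with $O(T/u)$ exceptions. Fix such an $\fa$ and a non-square $\delta$ with even valuation away from $S$ and $\fa$. The conductor of $L(\sqrt\delta)/L$ is bounded by a fixed power of $\log T$. By the Siegel--Walfisz theorem over $L$ \cite{mitsui}, the number of primes of norm at most $x$ which are inert in this extension is $(\frac12+o(1))x/\log x$, uniformly in $\delta$ and in $x\ge\exp\sqrt{\log T}$.

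Hence, in this range, at least $x/(4|\Gamma|\log x)$ primes $p\notin\cQ$ of norm at most $x$ lie below an inert prime. If $\delta$ satisfies the hypothesis for $\fd$, none of them divides $\fd/\fa$. By the upper bound sieve, the number of such $\fd$ is
\[\ll\frac{T}{\Nm\fa}(\log T)^{-1/(8|\Gamma|)}.\]
The sum of $1/\Nm\fa$ over all $\fa$ and all square classes $\delta$ is $(\log R)^{O(1)}$, so the total is $o(T)$. Now let $u\to\infty$.
\end{proof}

\subsection{Large primes}

Let $A$ be any \'etale $k$-algebra split by $L$, and let $\Gamma$ act on $\Sigma=\Hom_k(A,L)$. Enlarge $S$ so that every prime of the ring of $S$-integers of $A$ is principal, and fix a generator of each one.

For each $p$ choose a prime $w_p$ of $L$ above it, with Frobenius $\sigma_p\in\Gamma$. The map $h\mapsto h^{-1}(w_p)$ identifies the $\sigma_p$-orbits in $\Sigma$ with the primes of $A$ above $p$. For $\sigma_p$-stable subsets $a,\lambda\subset\Sigma$, we write
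\begin{itemize}
\item $\pi(p,a)\in A^*$ for the product of the generators of the primes in $a$;
\item $[\xi;p,\lambda]=\pm1$ for the product of the quadratic residue symbols of $\xi$ at the primes in $\lambda$, defined when $\xi$ has even valuation at each of them.
\end{itemize}
The symbol is multiplicative in $\xi$, and also in $\lambda$ with respect to symmetric difference.

A \emph{type} is a triple $(\sigma,a,\lambda)$, where $\sigma\in\Gamma$ and $a,\lambda\subset\Sigma$ are $\sigma$-stable. Two types $(\sigma,a,\lambda)$ and $(\sigma',a',\lambda')$ are \emph{linked} if
\[|\tau a\cap\lambda'|+|\tau\lambda\cap a'|\]
is odd for some $\tau\in\Gamma$. This relation is symmetric.

\begin{lemma}\label{lemma:bilinear}
There is an $\eta>0$, depending only on $L$, $A$ and $S$, such that for linked types, coefficients $|\alpha_p|,|\beta_q|\le1$ and $U\le T$ we have
\[\sum_{p,q}\alpha_p\beta_q\,[\pi(p,a);q,\lambda']\,[\pi(q,a');p,\lambda]\ll UR^{-\eta}\log T.\]
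The sum is over the primes $p\neq q$ of norm larger than $R$ with $\sigma_p=\sigma$, $\sigma_q=\sigma'$ and $\Nm p\,\Nm q\le U$.
\end{lemma}

\begin{proof}
We first bound the sum $\Omega$ over a box $\Nm p\le U_1$, $\Nm q\le U_2$. By symmetry we may assume that $U_2\le U_1$.

By quadratic reciprocity, $[\pi(p,a);q,\lambda']=\pm[\pi(q,\lambda');p,a]$, where the sign depends only on the square classes of $\pi(p,a)$ and $\pi(q,\lambda')$ at the places above $S$. After splitting the sum into boundedly many parts, we may ignore this sign.

Let $\fw_p$ be the prime of the fixed field $L^\sigma$ below $w_p$. It has norm $\Nm p$. The residue symbol of a unit equals that of its norm in an unramified extension, so the product of the two symbols is the quadratic residue symbol at $\fw_p$ of
\[\xi_q=\prod_{h\in a}h(\pi(q,\lambda'))\prod_{h\in\lambda}h(\pi(q,a'))\in L^\sigma.\]
This element is a unit away from $S$ and $q$, and its valuation at $\tau^{-1}w_q$ is $|\tau a\cap\lambda'|+|\tau\lambda\cap a'|$. Since the types are linked, the quadratic Hecke character $\psi_q$ of $L^\sigma$ defined by $\xi_q$ is ramified above $q$. We let it vanish on ideals which are not prime to $q$ and $S$. For $q\neq q'$, the character $\psi_q\psi_{q'}$ is then non-principal, with modulus of norm $\ll U_2^{O(1)}$. Landau's form of the P\'olya--Vinogradov inequality \cite{landau} gives constants $b,\eta_0>0$ such that
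\[\sum_{\Nm\fn\le x}\psi_q\psi_{q'}(\fn)\ll U_2^{\,b}\,x^{1-\eta_0}.\]

Fix an integer $j\ge(1+b)/\eta_0$. By H\"older's inequality,
\[|\Omega|^j\ll U_2^{j-1}\sum_q\Bigl|\sum_p\alpha_p\psi_q(\fw_p)\Bigr|^j=U_2^{j-1}\sum_{\Nm\fn\le U_1^j}c_\fn\sum_q\zeta_q\psi_q(\fn),\]
with $|c_\fn|\le j!$ and $|\zeta_q|=1$. By Cauchy--Schwarz in $\fn$, this is
\[\ll U_2^{j-1}U_1^{j/2}\bigl(U_2U_1^j+U_2^{2+b}U_1^{j(1-\eta_0)}\bigr)^{1/2}\ll U_1^jU_2^{j-1/2}.\]
Thus, for every box, $\Omega\ll U_1U_2\min(U_1,U_2)^{-2\eta}$ with $\eta=1/(4j)$.

Now cut the range of $\Nm p$ into $O(R^\eta\log T)$ intervals $(U_1/(1+R^{-\eta}),U_1]$. On each of them, the terms with $\Nm q\le U/U_1$ contribute $O(UR^{-2\eta})$. For the remaining terms, the integer $\Nm p\,\Nm q$ lies between $U/(1+R^{-\eta})$ and $U$. Each integer arises from $O(1)$ pairs, so there are $O(UR^{-\eta})$ such terms.
\end{proof}

A \emph{system} consists of an ideal $\fa$ as above, an element $\delta_0\in A^*$ with even valuation away from $S$ and $\fa$, an integer $r$, and the following data for $\nu=1,\dots,r$:
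\begin{itemize}
\item a set $\cP_\nu$ of primes of norm larger than $R$, all with the same Frobenius $\sigma_\nu$;
\item a $\sigma_\nu$-stable set $a_\nu\subset\Sigma$, and a group $\Lambda_\nu$ of $\sigma_\nu$-stable subsets of $\Sigma\smallsetminus a_\nu$;
\item a character $t_{\nu,p}:\Lambda_\nu\to\{\pm1\}$ for each $p\in\cP_\nu$.
\end{itemize}
Let $\cT$ be the set of tuples of distinct primes $p_\nu\in\cP_\nu$ with $\Nm(\fa p_1\cdots p_r)\le T$. Such a tuple is a \emph{solution} if the element $\delta=\delta_0\prod_\nu\pi(p_\nu,a_\nu)$ satisfies
\[[\delta;p_\nu,\lambda]=t_{\nu,p_\nu}(\lambda)\qquad\text{for all $\nu$ and all }\lambda\in\Lambda_\nu.\]
Let $K$ be the number of $(\lambda_\nu)\in\prod_\nu\Lambda_\nu$ such that no two of the $r$ types $(\sigma_\nu,a_\nu,\lambda_\nu)$ are linked.

\begin{lemma}\label{lemma:system}
The number of solutions is at most
\[\frac{K\,|\cT|}{\prod_\nu|\Lambda_\nu|}+O\Bigl(r!\,\frac{T}{\Nm\fa}R^{-\eta}(\log T)^2\Bigr).\]
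\end{lemma}

\begin{proof}
The number of solutions is the average over $(\lambda_\nu)$ of the sum over $\cT$ of $\prod_\nu t_{\nu,p_\nu}(\lambda_\nu)[\delta;p_\nu,\lambda_\nu]$. If no two types are linked, bound this sum by $|\cT|$. Otherwise, choose two linked indices and fix the other $r-2$ primes, with product $\fn$. What remains is a sum as in Lemma~\ref{lemma:bilinear}, with $U=T/\Nm(\fa\fn)$. The sum of $1/\Nm\fn$ over the other primes is $O((r-2)!\log T)$.
\end{proof}

We will count typical ideals by summing this bound, divided by $r!$, over a family of systems. For each $\fa$ there will be $(\log T)^{O(1)}$ systems, with an exponent independent of $B$. We choose $B$ so large that the error terms add up to $o(T)$, and from now on we only discuss the main terms.

\begin{proof}[Proof of Proposition~\ref{proposition:thin}]
By Lemma~\ref{lemma:small}, it is enough to bound the number of typical $\fd$ for which some $\delta$ as in the statement has odd valuation above some $p_\nu$.

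Take $A=L$, so that $\Sigma=\Gamma$. Let $\cP_\nu$ be given by a choice of $\sigma_\nu$ and by prescribing whether or not the primes lie in $\cQ$. We only use those choices for which the ideals are typical. Then $\delta=\delta_0\prod_\nu\pi(p_\nu,a_\nu)$, where $a_\nu=\emptyset$ if $p_\nu\notin\cQ$, and $a_\mu\neq\emptyset$ for some $\mu$. If $\sigma_\nu=1$ and $p_\nu\notin\cQ$, let $\Lambda_\nu=\{\emptyset,\{1\}\}$. Let all the other groups, and all the characters, be trivial. The tuple $(p_\nu)$ is a solution of this system.

The type $(1,\emptyset,\{1\})$ is linked to $(\sigma_\mu,a_\mu,\emptyset)$, so $K=1$. We have $\prod_\nu|\Lambda_\nu|\ge2^{\cL/(2|\Gamma|)-2\epsilon\cL}$. There are at most $2^{2\epsilon|\Gamma|\cL}$ choices for $(a_\nu)$, and $2^{O(\sqrt{\cL})}$ for the class of $\delta_0$. The sum of $|\cT|/r!$ over $\fa$, $r$ and $(\cP_\nu)$ is $O(T)$. So the main terms add up to at most
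\[T\cdot2^{O(\sqrt{\cL})-\cL/(4|\Gamma|)}=o(T).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:four}]
Here $\Sigma$ is the set of roots of $f$. An adapted element has the form $\delta=\delta_0\prod_\nu\pi(p_\nu,\{e_\nu\})$, where $e_\nu\in\Sigma$ is fixed by $\sigma_\nu=\sigma_{p_\nu}$. Let $\Sigma_0$ be the union of the $\Gamma$-orbits of the $e_\nu$.

{\bf Case $|\Sigma_0|\le2$.} Choose four roots outside $\Sigma_0$, and let $\delta'\in L^*$ be the product of the corresponding images of $\delta$. At a prime above $p_\nu$, the element $\delta'$ equals, modulo squares, $c_{p_\nu}^4$ times a product of differences of roots. So it is a local square there. By Lemma~\ref{lemma:small}, $\delta'$ is a square unless $\fd$ is one of $o(T)$ ideals.

{\bf Case $|\Sigma_0|\ge3$.} We show that this occurs for only $o(T)$ typical ideals. Fix $\Sigma_0$. For $\sigma\in\Gamma$ and $e\in\Sigma_0$ fixed by $\sigma$, consider the group of $\sigma$-stable subsets of $\Sigma\smallsetminus\{e\}$ of even cardinality. Choose in it a complement $\Lambda(\sigma,e)$ to the kernel of $\lambda\mapsto\lambda\cap\Sigma_0$. Let $\cP_\nu$ be given by $\sigma_\nu$, and put $\Lambda_\nu=\Lambda(\sigma_\nu,e_\nu)$. If $|\lambda|$ is even then $[c_p;p,\lambda]=1$, so the tuple $(p_\nu)$ is a solution of the system with $t_{\nu,p}(\lambda)=[e_\nu-\theta;p,\lambda]$. Here $e_\nu$ is viewed in $k_p$ by means of $w_p$.

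Let us bound $K$. For each $\Gamma$-orbit in $\Sigma_0$, choose an index $\mu$ with $e_\mu$ in that orbit. If the types of $\mu$ and $\nu$ are not linked, then $\tau e_\mu\in\lambda_\nu$ if and only if $e_\nu\in\tau\lambda_\mu$, for all $\tau\in\Gamma$. So the sets $\lambda_\mu$ at the chosen indices determine all the other sets $\lambda_\nu\cap\Sigma_0$, and hence all the $\lambda_\nu$. Thus $K\le2^{n^2}$.

For fixed $(\sigma_\nu)$, the sum of $\prod_\nu|\Lambda_\nu|^{-1}$ over the choices of $(e_\nu)$ is at most $\prod_\nu m(\sigma_\nu)$, where
\[m(\sigma)=\sum_{e\in\Sigma_0,\ \sigma e=e}|\Lambda(\sigma,e)|^{-1}.\]
We claim that $m(\sigma)\le1$ for all $\sigma$, and that $m(1)\le3/4$. Suppose that $\sigma$ has $i$ fixed points and $o$ orbits on $\Sigma_0$. Then $|\Lambda(\sigma,e)|\ge2^{o-2}$, and $|\Lambda(\sigma,e)|=2^{o-1}$ if $\sigma$ has an orbit of odd length outside $\Sigma_0$.
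\begin{itemize}
\item If $o>i$, then $m(\sigma)\le i\,2^{1-i}\le1$.
\item If $o=i\ge4$, then $m(\sigma)\le i\,2^{2-i}\le1$.
\item If $o=i=3$, then $|\Sigma\smallsetminus\Sigma_0|$ is odd, so $m(\sigma)=3/4$.
\end{itemize}
For $\sigma=1$, either $\Sigma_0\neq\Sigma$ and $m(1)=i\,2^{1-i}\le3/4$, or $i=n\ge6$ and $m(1)\le3/8$. This proves the claim.

A typical ideal has $\sigma_\nu=1$ for at least $\cL/(2|\Gamma|)$ indices. So the main terms add up to at most
\[T\cdot2^{O(\sqrt{\cL})}(3/4)^{\cL/(2|\Gamma|)}=o(T).\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{theorem:twists}}\label{sect:twists}

Given $S$, let $\fd=\fd(\chi)$ be the product of the primes outside $S$ at which $\chi$ ramifies. The map $\chi\mapsto\fd$ has fibres of bounded size, and there are $\gg T$ quadratic characters with conductor of norm at most $T$ \cite{datskovsky-wright}. So a property of almost all $\fd$ holds for almost all $\chi$.

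Let $X\to X_0$ be a double cover of curves over a finite extension $L$ of $k$. If $S$ is large enough, then for every $\chi$ and every prime $w$ of $L$ not above $S$ we have the following.
\begin{enumerate}[(a)]
\item If $w\nmid\fd$, the covers $X^\chi$ and $X$ are isomorphic over an unramified extension of $L_w$.
\item If $w\mid\fd$, the image in $X_0$ of any point of $X^\chi(L_w)$ reduces into the branch locus.
\end{enumerate}
For (b), note that the fibre of $X$ over any other point of $X_0(L_w)$ is unramified, so its twist by a ramified character has no $L_w$-point.

We also use Lemma~\ref{lemma:stoll}(ii) in the following form, where $Z$, $F$ and $\cK$ are as in that lemma.
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item For almost all $\chi$, there is no $s\in\cK$ such that $x_w(s)$ reduces into $F$ for all $w\mid\fd$.
\end{enumerate}
Indeed, the sum of $1/\Nm p$ over the primes $p$ below $\cC_i$ diverges, so almost every $\fd$ is divisible by a prime from each $\cC_i$.

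\subsection{Quotients of genus $1$}

This case of the theorem is the next proposition with $L=k$. We need general $L$ for quotients of genus $0$.

\begin{proposition}\label{proposition:bielliptic}
Let $L/k$ be a finite extension, and let $X\to E$ be a double cover over $L$, with $X$ hyperbolic and $E$ of genus $1$. For almost all quadratic characters $\chi$ of $G_k$, every element of $\Sel(X^\chi/L)$ comes from a ramification point.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:stoll}(i) we may enlarge $L$. We start with some choices which do not depend on $\chi$.

Let $F\subset E$ be the branch locus. For each $O\in F$, regard $E$ as an elliptic curve with origin $O$, and let $Y\to E$ be the cover $Y_E$ of \S\ref{subsect:Y}. Put $F'=[3]^{-1}F$, and let $F''\subset Y$ be the preimage of $F'$. We assume that $L/k$ is Galois and that, for each $O$, the cover $Y$ and all the points of $F$, $F'$ and $F''$ are defined over $L$.

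For $m\ge1$, let $\cQ$ be the set of primes $p$ of $k$ such that $3^m$ divides $|E(\FF_w)|$ for some $w\mid p$. At a good prime $p$, the product $\prod_{w\mid p}|E(\FF_w)|$ is the value at Frobenius of the function $\det(1-\gamma)$ on the image of $G_k$ in $\mathrm{GL}(T_3\Res_{L/k}E)$. This is an analytic function on a compact $3$-adic Lie group. It does not vanish at Frobenius elements, which are dense, so its zero set has measure $0$. By Chebotarev's theorem we may fix $m$ so that $\cQ$ has upper density less than $1/(16[L:k]^2)$.

By the Mordell--Weil theorem, we may fix a multiple $N$ of $3^m$ such that
\begin{equation}\label{eq:N}
F'\cap N\cdot E(L)=\{O\}\qquad\text{for each choice of }O.
\end{equation}
Finally, choose $S$ so large that, away from $S$, all these curves and covers have good reduction and distinct points of $F'$ have distinct reductions.

Now let $s\in\Sel(X^\chi/L)$, with image $t\in\Sel(E/L)$. In each of the following steps we discard a set of characters of density $0$ which does not depend on $s$.

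{\bf Step 1.} \emph{For some $O\in F$, the section $t$ lifts along $[3N]:E\to E$.}

The Selmer sections of $E$ which lift to none of these covers form a compact set, which contains no $s_O$ with $O\in F$. By (b), $x_w(t)$ reduces into $F$ for all $w\mid\fd$, so the assertion follows from (c).

Fix such an $O$. There is a lift $t'$ of $t$ along $[3]$ which in turn lifts along $[N]$. Let $X'$ be the pullback of $X^\chi\to E$ along $[3]$. It is \'etale over $X^\chi$, and it is a double cover of $E$ branched at $F'$. The section $s$ lifts to a section $s'$ of $X'$ with image $t'$.

{\bf Step 2.} \emph{The section $t'$ is the image of a Selmer section of $Y$.}

Since $F'$ contains $E[3]$, the four functions $x-a_i$ have even divisors on $X'$. Their square roots define $\mu_2$-torsors over $X'$, whose pullbacks along $s'$ are classes $\delta_i\in L^*/L^{*2}$. In $L_w$, the class $\delta_i$ is that of the fibre at $x_w(s')$. By (a), $\delta_i$ has even valuation away from $S$ and $\fd$.

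Let $w$ lie above a prime $p\mid\fd$ with $p\notin\cQ$. By (b), the point $x_w(t')$ has the same reduction as some $b\in F'$. It lies in $N\cdot E(L_w)$, so if $b$ had order $3$ then $3^m$ would divide $|E(\FF_w)|$. Hence $b$ does not have order $3$. The cover $Y\to E$ is therefore \'etale and split above $b$, and $x_w(t')$ lifts to $Y(L_w)$ by Hensel's lemma. So each $\delta_i$ is a square in $L_w$.

By Proposition~\ref{proposition:thin}, for almost all $\chi$ the $\delta_i$ are squares. Then $s'$ lifts to the normalization of $X'\times_EY$, which is \'etale over $X'$. Let $s''\in\Sel(Y/L)$ be the image of this lift. It maps to $t'$.

{\bf Step 3.} \emph{We have $t=s_O$.}

Consider the compact set of Selmer sections of $Y$ whose image in $E$ lifts along $[N]$. Let $\cK$ be obtained by removing from it the sections of the points above $O$. These points are rigid by Proposition~\ref{proposition:level}, so $\cK$ is still compact. By \eqref{eq:N}, it contains the section of no point of $F''$. On the other hand, $x_w(s'')$ reduces into $F''$ for all $w\mid\fd$. By (c), for almost all $\chi$ we have $s''\notin\cK$. So $s''$ is the section of a point above $O$, and $t=s_O$.

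By Lemma~\ref{lemma:stoll}(i), $s$ is the section of the ramification point above $O$.
\end{proof}

\subsection{Quotients of genus $0$}

If the conic $C/\iota$ has no rational point, it has no point over some completion, and no twist has a Selmer section. So we may assume that $C^\chi$ has the equation $dy^2=f(x)$, where $\chi$ is the character of $k(\sqrt d)$ and $f$ is separable of even degree $n\ge6$. Choose $A=k[\theta]$, $L$ and $S$ as in Proposition~\ref{proposition:four}. Assume also that the leading coefficient of $f$ is an $S$-unit and that the $S$-integers of $k$ form a principal ideal domain.

We use the usual $2$-descent on $C^\chi$, see \cite{bruin-stoll}. The points $z\in\PP(A)$ such that $z^2$ has the form $a-b\theta$ form a curve, which maps to $\PP^1$ by $z\mapsto(a:b)$. This map is a torsor under $M=(\Res_{A/k}\mu_2)/\mu_2$ away from the roots of $f$, and it has ramification index $2$ above them. So its normalized pullback to $C^\chi$ is an $M$-torsor. Over $k$ and over its completions we have an exact sequence of the form
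\[k^*/k^{*2}\to A^*/A^{*2}\to H^1(k,M)\to\Br(k).\]
The fibre of the torsor at a non-Weierstrass point above $(a:b)$ has the class of $a-b\theta$.

Let $s\in\Sel(C^\chi/k)$, and pull back the torsor along $s$. At each place, the resulting class is that of the fibre at a local point. This class is locally constant in the point, so we may take a point which is not a Weierstrass point. The image in $\Br(k)$ is then locally trivial, hence trivial. So the class comes from some $\delta\in A^*$, and for each $p\notin S$ we have
\[\delta=c_p(a_p-b_p\theta)\quad\text{modulo squares in }A\otimes k_p,\]
where $c_p\in k_p^*$ and $a_p,b_p$ are coprime integers of $k_p$.

The element $a_p-b_p\theta$ is a unit at all primes of $A$ above $p$ with at most one exception, given by a root $e\in k_p$ with $a_p\equiv b_pe$. In particular $c_p$ has even valuation for all but finitely many $p$. Multiplying $\delta$ by an element of $k^*$, we may assume that all the $c_p$ are units. Up to a unit, the norm of $a_p-b_p\theta$ is $d$ times a square, so it has odd valuation if and only if $p\mid\fd$. In that case $b_p$ is a unit, and $a_p-b_p\theta\equiv b_p(e-\theta)$ modulo $p$. Thus $\delta$ is adapted to $\fd$.

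By Proposition~\ref{proposition:four}, for almost all $\chi$ there are four roots such that $e_1(\delta)\cdots e_4(\delta)$ is a square in $L$. Put $h=\prod_i(x-e_i)$, and let $X$ be the \'etale double cover of $C_L$ obtained by adjoining $\sqrt h$. It is geometrically connected, since $n>4$, and it is a double cover of the genus $1$ curve $v^2=h(x)$. The corresponding twist $X^\chi$ is obtained from $C^\chi_L$ by adjoining $\sqrt h$. The pullback along $s|_{G_L}$ of the $\mu_2$-torsor $X^\chi\to C_L^\chi$ is the class of $e_1(\delta)\cdots e_4(\delta)$. Hence $s|_{G_L}$ lifts to $X^\chi$.

There are finitely many choices for $X$. By Proposition~\ref{proposition:bielliptic}, for almost all $\chi$ the lift comes from a ramification point, which lies above a Weierstrass point of $C^\chi$. So all the $x_p(s)$ are Weierstrass points, and $s$ comes from a rational Weierstrass point by Lemma~\ref{lemma:stoll}(i). \qed

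\section{Proof of Theorem~\ref{theorem:towers}}

Let $(Z,F)$ be either the Fermat quartic with the set of points where $xyz=0$, or $X_0(64)$ with its set of cusps. In both cases $Z$ has level $2$ at each point of $F$. On the quartic, each of these points is fixed by the change of sign of a coordinate, and the quotient has genus $1$. On $X_0(64)$, the map $\tau\mapsto2\tau$ defines a double cover of the elliptic curve $X_0(32)$ which is ramified at $\infty$. The automorphisms of $X_0(64)$ are transitive on the cusps, because $\Gamma_0(64)$ is conjugate to the normal subgroup of $\mathrm{SL}_2(\ZZ)$ of matrices which are scalar modulo $8$.

Let $L/k$ be a finite extension over which the points of $F$ are rational. They are rigid by Proposition~\ref{proposition:level}, so the complement of their sections in $\Sel(Z/L)$ is compact. Apply Lemma~\ref{lemma:stoll}(ii) to it, and choose in each $\cC_i$ an odd prime of absolute degree $1$. We obtain a finite set of primes $W$ such that any Selmer section whose local points reduce into $F$ at all $w\in W$ comes from $F$.

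Now let $C\to Z$ be a non-constant map of curves over $k$, and suppose that the image of $C(L_w)$ reduces into $F$ for all $w\in W$. Then the local points of any Selmer section of $C$ lie above $F$. By Lemma~\ref{lemma:stoll}(i), the section comes from a point of $C(k)$. It remains to check this hypothesis for the curves of the theorem.

Let $C$ be the Fermat curve of degree $n$, where $n$ is divisible by $4$ and by $\Nm w-1$ for all $w\in W$. It maps to the quartic by raising the coordinates to the power $n/4$. The $n$-th power of a unit of $L_w$ is $1$ modulo $w$, so every point of $C(L_w)$ satisfies $xyz\equiv0$ modulo $w$, as required.

For the modular curves, let $w\in W$ and $p=\Nm w$. Choose a prime $\ell_w\neq p$ congruent to $-1$ modulo $4\prod_{|a|\le2\sqrt p}(4p-a^2)$. All the polynomials $X^2-aX+p$ with $|a|\le2\sqrt p$ are irreducible modulo $\ell_w$, so no elliptic curve over $\FF_p$ has a rational subgroup of order $\ell_w$. Every non-cuspidal point of $X_0(\ell_w)(\FF_p)$ comes from such a subgroup \cite[VI, Proposition 3.2]{deligne-rapoport}, so there is none. Hence no point of $X_0(\ell_w)(L_w)$ has integral $j$-invariant. If $n$ is divisible by $64$ and by all the $\ell_w$, it follows that the $L_w$-points of $X_0(n)$ and of $X_1(n)$ reduce to cusps of $X_0(64)$. \qed

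\end{document}
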